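\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbf{Z}}\def\Q{\mathbf{Q}}\def\R{\mathbf{R}}\def\C{\mathbf{C}}
\def\A{\mathbf{A}}\def\P{\mathbf{P}}
\def\M{\mathcal{M}}\def\G{\mathcal{G}}\def\K{\mathcal{K}}\def\GW{\mathcal{GW}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Gen}{Gen}
\DeclareMathOperator{\real}{Re}

\title[Gorenstein Hilbert schemes and hermitian K-theory]{Gorenstein Hilbert schemes,
hermitian K-theory, and a Dold--Thom theorem for threefolds}
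\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\A^1$-homotopy type of the Hilbert scheme of oriented Gorenstein
subschemes of affine $n$-space as the number of points goes to infinity. For every
fixed $n\geq 3$, over any ring, it is hermitian K-theory. This was known only for
$n=\infty$, and it is false for $n\leq 2$. For a smooth complex threefold $X$, we prove a
statement in finite degree: the $i$th homotopy group of the oriented Gorenstein Hilbert
scheme of $d$ points on $X$ is the connective real K-homology group $ko_i(X)$, once
$d\geq(3i+3)^{9/2}$. The main tool is a construction that lowers the number of
generators of a self-dual module, at the cost of adding a complete intersection.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the topology of the Gorenstein locus in the Hilbert scheme of points. An
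\emph{orientation} of a finite scheme $Z$ over a field is a linear function $\varphi$ on
$O(Z)$ such that the symmetric form $\varphi(ab)$ is nondegenerate. An orientation exists
exactly when $Z$ is Gorenstein. Write $H_d(X)$ for the space of oriented subschemes of
degree $d$ in a variety $X$. We show that, for $n\geq 3$ fixed and $d$ going to infinity,
the bilinear form is all that $H_d(\A^n)$ remembers up to homotopy: the limit is the
Grothendieck--Witt space, which represents hermitian K-theory (Theorem \ref{main} and
Corollary \ref{gw}). Over the complex numbers the limit is $BO$. The bound $n\geq 3$ is
optimal (Proposition \ref{low}).

On a smooth threefold $X$ over $\C$, the spaces $H_d(X)$ are smooth varieties, and we can
say more. We prove that
$$\pi_iH_d(X)\cong ko_i(X)\qquad\text{for } i\geq 1,\ d\geq (3i+3)^{9/2}$$
(Theorem \ref{threefold}). Dold and Thom showed that the symmetric powers of a space
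compute its ordinary homology \cite{DT}; thus Gorenstein Hilbert schemes compute real
K-homology. For example, the stable homotopy groups of the varieties $H_d(\C^3)$ are
$\Z/2,\Z/2,0,\Z,0,0,0,\Z$, repeating with period 8.

Earlier computations of this kind let the ambient dimension go to infinity. Hoyois,
Jelisiejew, Nardin, Totaro, and Yakerson identified $\Hilb_d(\A^\infty)$ with a
Grassmannian, and hence obtained a model for algebraic K-theory \cite{HJNTY}. Hoyois,
Jelisiejew, Nardin, and Yakerson then showed that the oriented Gorenstein Hilbert schemes
of $\A^\infty$ give a model for hermitian K-theory \cite{HJNY}. That is the closest result
to ours. Both proofs degenerate an algebra of degree $d$ to one that needs about $d$
generators, and so they do not apply when $n$ is fixed and $d$ is large. In that regime the
Gorenstein locus is complicated. It is reducible in general for $n\geq 4$, and nonreduced for
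$n\geq 12$ \cite{Oszer}. The case $n=1$ is classical: $H_d(\A^1)$ is the space of based
rational functions of degree $d$, which Segal showed to approximate $\Omega^2S^2$
\cite{Segal79}.

For finite $n$, Totaro used the scaling action of $\mathbf{G}_m$ to show that
$\Hilb_d(\C^n)$ is homotopy equivalent to its subspace of schemes supported at the origin.
He asked whether this is an $\A^1$-homotopy equivalence \cite{Totaro}. His method does not
apply to the Gorenstein locus, since the limit of a Gorenstein scheme under scaling need not
be Gorenstein. In fact the analogous statement for $H_d(\A^n)$ is false for each $d\geq 2$.
Nevertheless, we show that it holds in the limit $d\to\infty$, as an $\A^1$-homotopy
equivalence over any ring (Theorem \ref{punctual}).

The idea of the proof is that an oriented Gorenstein scheme is a self-dual module with one
generator, while self-dual modules with arbitrarily many generators are easy to understand.
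We show how to trade two generators for one (Proposition \ref{merge}). The module is
placed in the middle of a three-step filtration whose outer steps are a complete
intersection. Two equations of the complete intersection carry the two generators, and a
third equation makes the form nondegenerate. This is where $n\geq 3$ comes from.

We do not obtain a stable range in finite degree for $n\geq 4$, and we have not tried to
optimize the exponent $9/2$.

\section{Main results}
\label{section:main}

In this section we state the results and deduce their corollaries.

Let $k$ be a commutative ring. A \emph{presheaf} means a functor from $k$-algebras to
spaces. For a presheaf $F$, let $\Sing F(R)$ be the realization of the simplicial space
$F(R[\Delta^\bullet])$. A map is an \emph{$\A^1$-equivalence} if it becomes an equivalence
after applying $\Sing$. Such a map gives an isomorphism in the Morel--Voevodsky category
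$H(k)$. Two maps $F\to F'$ are \emph{homotopic}, written $\simeq$, if they are joined by a
chain of maps $F\times\A^1\to F'$. Colimits are homotopy colimits.

It is useful to allow more general ambient spaces than $\A^n$. Let $P=k[x_1,\ldots,x_n]$.
An \emph{oriented cover} of $\A^n$ is a scheme $X=\Spec B$, where $B$ is a $P$-algebra
that is free of finite rank $\delta\geq 1$, together with a $P$-linear map
$\tau\colon B\to P$ such that $\tau(aa')$ is a perfect pairing. The basic example is $\A^n$
itself. Over a field, every smooth connected affine variety of dimension $n$ with trivial
canonical bundle is an oriented cover. Indeed, a Noether normalization is flat, hence free
by the Quillen--Suslin theorem, and $\Hom_P(B,P)\cong\omega_X\cong B$.

For a $k$-algebra $R$, put $B_R=B\otimes_kR$. A \emph{self-dual module} over $R$ is a
$B_R$-module $M$, finitely generated and projective over $R$, with a unimodular symmetric
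$R$-bilinear form $b$ that is \emph{balanced}: $b(am,m')=b(m,am')$ for $a\in B_R$. Let
$\M(R)$ be the groupoid of self-dual modules, and $\M_d(R)$ the part of rank $d$. Define
$\G^X(R)$ to be the group completion of $\Sing\M(R)$ under orthogonal sum, and let $\G^X_d$
be its part of rank $d$. This is the hermitian version of the K-homology of $X$ considered
by Grayson and Walker \cite{GraysonWalker}. The scheme $H_d=H_d(X)$ classifies finite
locally free subschemes $Z\subset X_R$ of degree $d$ with an orientation $O(Z)\to R$. It
maps to $\M_d$ by $Z\mapsto O(Z)$.

Let $g_i\in R[x_i]$ be monic polynomials of positive degree, for $1\le i\le n$. The
quotient $R[x_1,\ldots,x_n]/(g)$ has a basis of monomials, and the coefficient of the top
monomial $\prod x_i^{\deg g_i-1}$ is an orientation. Composing with $\tau$ gives an
orientation $\Res_g$ of
$$K(g)=K(g_1,\ldots,g_n):=B_R/(g_1,\ldots,g_n).$$
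For $M$ in $\M_d(R)$, $d\geq 1$, let $\chi_i\in R[x_i]$ be the characteristic polynomial
of $x_i$ on $M$. For an even number $m\geq 2$, define
$$\sigma_m(M)=M\oplus K\bigl((\chi_1+1)^m,x_2,\ldots,x_n\bigr).$$
Since $\chi_1+1$ acts as the identity on $M$, the two summands have disjoint supports. So
$\sigma_m$ also defines a morphism $H_d\to H_{(1+\delta m)d}$. For $X=\A^n$, it adds to
$Z$ a subscheme of the $x_1$-axis. Fix $d\geq 1$, and let $H_\infty(X)$ be the colimit of
$$H_d\xrightarrow{\sigma_2}H_{(1+2\delta)d}\xrightarrow{\sigma_4}
H_{(1+2\delta)(1+4\delta)d}\xrightarrow{\sigma_6}\cdots.$$

\begin{theorem}\label{main}
Let $X$ be an oriented cover of $\A^n$ over any commutative ring, with $n\geq 3$. Then
$Z\mapsto O(Z)$ induces an equivalence $\Sing H_\infty(X)\to\G^X_d$.
\end{theorem}

Let $\GW(R)$ be the Grothendieck--Witt space, that is, the group completion of the groupoid
of unimodular symmetric bilinear forms over $R$.

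\begin{corollary}\label{gw}
Let $n\geq 3$. Then $H_\infty(\A^n)$ is $\A^1$-equivalent to the rank zero part of $\GW$.
In particular, over any field or over $\Z$, there is an isomorphism in $H(k)$
$$\Z\times H_\infty(\A^n)\cong\GW.$$
\end{corollary}

\begin{proof}
For $X=\A^n$, multiplying the operators $x_i$ by $t\in\A^1$ deforms $\M$ to the presheaf
of forms. Since $\Sing$ commutes with group completion, $\G^X=\Sing\GW$. The parts of rank
$d$ and of rank zero are identified by adding $\langle1\rangle^{\oplus d}$.
\end{proof}

The next corollary is a stable analog, in higher dimensions, of Cazanave's classification
of rational functions up to homotopy \cite{Cazanave}.

\begin{corollary}\label{chains}
Let $k$ be an infinite field of characteristic not $2$, and let $n\geq 3$. Two $k$-points
$Z,Z'$ of $H_d(\A^n)$ have isometric forms if and only if, for some $m$, the points
$\sigma_mZ$ and $\sigma_mZ'$ are connected by a chain of affine lines. In particular,
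every finite Gorenstein subscheme of $\A^n$, after adding a disjoint subscheme of a line,
can be connected to a subscheme of that line by a chain of affine lines inside the
Gorenstein locus.
\end{corollary}

\begin{proof}
By Harder's theorem, every unimodular form over $k[t]$ comes from $k$
\cite[Chapter VII]{Lam}. So $\pi_0\Sing\GW(k)$ is the Grothendieck--Witt group of $k$. The
first statement now follows from Corollary \ref{gw}, Witt cancellation, and Lemma
\ref{compose} below. For the second, choose an orientation of $Z$ and diagonalize its
form. Then take $Z'$ to be $d$ distinct $k$-points on the $x_1$-axis, suitably oriented.
\end{proof}

Let $H_d^0(\A^n)\subset H_d(\A^n)$ be the closed subscheme defined by $\chi_i=x_i^d$ for
all $i$. Its points are the oriented schemes supported at the origin. For $d\geq 2$ this
inclusion is not even surjective on connected components of real points. Indeed, the socle
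of a nonreduced local algebra is isotropic, whereas $d$ distinct real points carry a
definite form.

\begin{theorem}\label{punctual}
Let $n\geq 3$. There are morphisms $\kappa\colon H_d(\A^n)\to H_{d+2d^n}(\A^n)$,
homotopic to $\sigma_{2d^{n-1}}$, that preserve the subschemes $H^0$. Over any ring, the
inclusion
$$\operatorname{colim}_\kappa H^0_d(\A^n)\to\operatorname{colim}_\kappa H_d(\A^n)$$
is an $\A^1$-equivalence, and both sides are $\A^1$-equivalent to $H_\infty(\A^n)$.
\end{theorem}

We now turn to complex varieties, in the classical topology. Let $ko$ be the connective
real K-theory spectrum. Write $\Omega^\infty_0(ko\wedge X_+)$ for the identity component
of the infinite loop space whose homotopy groups are $ko_i(X)$.

\begin{theorem}\label{complex}
Let $X$ be a smooth connected affine variety over $\C$, of dimension at least $3$, with
trivial canonical bundle. Then $H_\infty(X)$ is weakly equivalent to
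$\Omega^\infty_0(ko\wedge X_+)$. In particular, $H_\infty(\C^n)\simeq BO$ for $n\geq 3$.
\end{theorem}

A map is \emph{$q$-connected} if it is bijective on $\pi_i$ for $i<q$ and surjective on
$\pi_q$. The next theorem needs no assumption on the canonical bundle, and $X$ may be
projective.

\begin{theorem}\label{threefold}
Let $X$ be a smooth connected quasi-projective threefold over $\C$. There is a map
$$H_d(X)\to\Omega^\infty_0(ko\wedge X_+)$$
which is $q$-connected whenever $q\geq 2$ and $d\geq(3q)^{9/2}$.
\end{theorem}

For $X$ affine, we also show that the homotopy groups of the Gorenstein locus itself,
without orientations, stabilize in the same range (Proposition \ref{stability}).

\begin{corollary}\label{betti}
For $X$ as in Theorem \ref{threefold}, put $c_i=\sum_{j\geq0}b_{i-4j}(X)$. If $i\geq 1$
and $d\geq(3i+3)^{9/2}$, then the $i$th Betti number of $H_d(X)$ is the coefficient of
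$t^i$ in
$$\prod_{j\geq 1}\frac{(1+t^{2j-1})^{c_{2j-1}}}{(1-t^{2j})^{c_{2j}}}.$$
\end{corollary}

\begin{proof}
The group $ko_i(X)$ has rank $c_i$. The rational homology of a connected infinite loop
space is the free graded-commutative algebra on its rational homotopy groups.
\end{proof}

\section{Adding a complete intersection}

Here we check that the maps $\sigma_m$ compose as expected, and that on $\M$ they only add
a hyperbolic module. We assume that $n\geq 3$ until the end of section
\ref{section:punctual}.

Let $Q_{d,r}(R)$ be the set of isomorphism classes of $M\in\M_d(R)$ together with an
ordered list of $r$ generators of $M$ as a $B_R$-module. Then $Q_{d,1}=H_d$: a generator
$v$ corresponds to the orientation $a\mapsto b(av,v)$. Define
$\iota\colon Q_{d,r}\to Q_{d,r+1}$ by appending $0$ to the list.

Let $Z$ be an oriented subscheme disjoint from the support of $M$. Write $M\sqcup Z$ for
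$M\oplus O(Z)$, where the first generator $v$ is replaced by $(v,1)$ and the others are
unchanged. This extends $\sigma_m$ to all the $Q_{d,r}$, and $\sigma_m\iota=\iota\sigma_m$.

Call a system $g_1,\ldots,g_n$ \emph{triangular} if, after renumbering the variables and
the equations, $g_i$ lies in $R[x_1,\ldots,x_i]$ and is monic in $x_i$. Its zero scheme
$V(g)\subset\A^n$ is a tower of monogenic extensions, and we orient it by the coefficient of
the top monomial, as before. Consider oriented subschemes of $\A^n_{\Z}$ on which $x_1$
is nilpotent. Write $E\sim E'$ if two of them are joined by a chain of such subschemes over
$\Z[t]$.

\begin{lemma}\label{monomial}
\begin{enumerate}
\item Any two schemes $V(x_1^{a_1},\ldots,x_n^{a_n})$ of the same degree are joined by a
chain of families on which all the coordinates are nilpotent.
\item For $m$ and $m'$ even,
$$V(x_1^m,x_2,\ldots,x_n)\sqcup V(x_1^{m'},x_2-1,x_3,\ldots,x_n)\sim
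V(x_1^{m+m'},x_2,\ldots,x_n).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y,z$ be two of the variables. The families $V(y^a-tz,z^b)$ and $V(y^{ab},z-ty^a)$
are triangular. They agree at $t=1$, including their orientations, because the two bases
correspond by $y^iz^j=y^{i+aj}$. So $V(y^a,z^b)$ is joined to $V(y^{ab},z)$, which gives
(1).

For (2), we omit $x_3,\ldots,x_n$. By (1) and its translate, the left side can be replaced
by $V(x_1,x_2^m)\sqcup V(x_1,(x_2-1)^{m'})$. This is the scheme
$V(x_1,x_2^m(x_2-1)^{m'})$, but with its orientation multiplied by a unit $u$. That unit
is $(x_2-1)^{m'}$ on the first piece and $x_2^m$ on the second. As $m'$ is even, $u-1$ is
nilpotent, so the units $1+t(u-1)$ connect the two orientations. Now use the family
$V(x_1,x_2^m(x_2-t)^{m'})$, and then (1).
\end{proof}

For $E\subset\A^n_\Z$ as above and $h\in R[x_1]$ monic, let $h^*E$ be the inverse image of
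$E$ under the map $(h(x_1),x_2,\ldots,x_n)\colon X_R\to\A^n_R$. We orient it by composing
three functions: $\tau$, the top coefficient of $R[x_1]$ over $R[h]$, and the orientation
of $E$. For $g_i\in\Z[x_i]$ we have $h^*V(x_1^m,g_2,\ldots,g_n)=K(h^m,g_2,\ldots,g_n)$.
Since $h$ is nilpotent on $h^*E$, the map
$$M\mapsto M\sqcup(\chi_1+1)^*E$$
is defined on $Q_{d,r}$ and on $\M_d$. Up to homotopy, it depends only on the class of $E$
under $\sim$.

\begin{lemma}\label{compose}
On $Q_{d,r}$ and on $\M_d$, we have $\sigma_{m'}\sigma_m\simeq\sigma_{m''}$, where
$1+\delta m''=(1+\delta m)(1+\delta m')$.
\end{lemma}

\begin{proof}
Put $a=1+\delta m$, and let $\chi'$ be the characteristic polynomial of $x_1$ on
$\sigma_m(M)$. It has degree $ad$. The map $\sigma_{m'}$ adds
$K((\chi'+1)^{m'},x_2,\ldots,x_n)$. Translate this scheme along $x_2$ until it lies in
$x_2=1$; it stays disjoint from $\sigma_m(M)$, on which $\chi'+1$ is the identity. Then
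interpolate linearly from $\chi'+1$ to $(\chi_1+1)^a$. These polynomials are monic of the
same degree, and they act as the identity on $M$. So the scheme stays disjoint from $M$. It
also stays disjoint from the scheme added by $\sigma_m$, which lies in $x_2=0$. We arrive at
$$M\sqcup(\chi_1+1)^*\bigl(V(x_1^m,x_2,\ldots,x_n)\sqcup
V(x_1^{am'},x_2-1,x_3,\ldots,x_n)\bigr).$$
Now apply Lemma \ref{monomial}(2), with $m''=m+am'$.
\end{proof}

Infinitely many of the numbers $1+2\delta,1+4\delta,\ldots$ are powers of a given number
$1+\delta m$. So Lemma \ref{compose} has the following consequence.
\begin{equation}\label{cofinal}
\parbox{0.85\textwidth}{Given $m$, every long enough composite of transition maps in the
definition of $H_\infty$ is homotopic to $\sigma_{m'}\sigma_m$ for some $m'$.}
\end{equation}

For a $B_R$-module $N$ that is finitely generated and projective over $R$, let
$\Hyp(N)=N\oplus\Hom_R(N,R)$ with its hyperbolic form. Put
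$$T=\Hyp\bigl(B/(x_1,\ldots,x_n)\bigr)\in\M_{2\delta}(k).$$
The next lemma uses the Rees construction, in the same way as \cite{HJNTY,HJNY}.

\begin{lemma}\label{rees}
There are homotopies in $\M$, natural in the data, as follows.
\begin{enumerate}
\item If $N\subset M$ is an isotropic $B_R$-submodule which is a summand over $R$, then
$M\simeq N^\perp/N\oplus\Hyp(N)$.
\item If $0\to N'\to N\to N''\to0$ is an exact sequence of $B_R$-modules, finitely
generated and projective over $R$, then $\Hyp(N)\simeq\Hyp(N')\oplus\Hyp(N'')$.
\item $\Hyp(K(g))\simeq T^{\oplus j}$, where $j=\prod\deg g_i$.
\item $\sigma_m(M)\simeq M\oplus T^{\oplus dm/2}$ for $M$ of rank $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the submodule $t^{-1}N[t]+N^\perp[t]+tM[t]$ of $M[t,t^{-1}]$ is a self-dual module
over $R[t]$, and its fibers at $t=1$ and $t=0$ are the two sides. For (2), apply (1) to
$N'\subset\Hyp(N)$. For (3), deform $g_i$ linearly to $x_i^{\deg g_i}$, filter by
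monomials, and use (2). For (4), deform $\chi_1+1$ to $x_1^d$. In
$K(x_1^{dm},x_2,\ldots,x_n)$, the ideal generated by $x_1^{dm/2}$ is its own orthogonal
complement, and it is isomorphic to $K(x_1^{dm/2},x_2,\ldots,x_n)$. So (1) and (3) apply.
\end{proof}

\section{Removing a generator}

This section contains the main construction. One can compare it with the algebra
$R\oplus V\oplus R$ attached to a form $V$ in \cite{HJNY}. We replace the two copies of $R$
by a large complete intersection, and this is what keeps the embedding dimension fixed. We
begin with some linear algebra.

\begin{lemma}\label{linear}
Let $F$ be a $B_R$-module with a balanced symmetric $R$-bilinear form $\beta$. Let
$L\subset F$ be a submodule such that $F/L$ is projective of finite rank $c$ over $R$. Let
$\theta\colon L\to M$ be a surjection of $B_R$-modules, with $(M,b)\in\M_d(R)$, such that
$\beta|_L=\theta^*b$. Suppose that the map $\ker\theta\to\Hom_R(F/L,R)$ given by $\beta$ is
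surjective.

Then the quotient $M'$ of $F$ by the radical of $\beta$ lies in $\M_{d+2c}(R)$, and its
formation commutes with base change. The image $N$ of $\ker\theta$ in $M'$ is an isotropic
summand, with $N\cong\Hom_R(F/L,R)$ and $N^\perp/N=M$.
\end{lemma}

\begin{proof}
The kernel $N_0$ of $\ker\theta\to\Hom_R(F/L,R)$ lies in the radical. The module $F/N_0$
has a filtration with quotients $\Hom_R(F/L,R)$, $M$, and $F/L$. So it is projective of
rank $d+2c$. Split this filtration over $R$. The form becomes block anti-triangular, and
the blocks on the antidiagonal are the evaluation pairing, $b$, and the evaluation pairing
again. So $F/N_0$ is unimodular, which means that $N_0$ is the whole radical. Finally, a
unimodular quotient of $(F,\beta)$ remains a unimodular quotient after any base change.
\end{proof}

\begin{proposition}\label{merge}
Let $d,r\geq 1$ and $m=2d^{n-1}$. There is a map
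$$\rho\colon Q_{d,r+1}\to Q_{(1+\delta m)d,\,r}$$
with the following properties.
\begin{enumerate}
\item The composite $\rho\iota$ is homotopic to $\sigma_m$.
\item After forgetting the generators, $\rho(M)\simeq M\oplus T^{\oplus d^n}\simeq\sigma_m(M)$
in $\M$, naturally in $M\in Q_{d,r+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M$ have generators $v,u_1,\ldots,u_{r-1},w$. To construct $\rho$ and the homotopy
together, let $t$ be an element of $R$ with $tw=0$. Put
$$g_1=\chi_1+t,\qquad g_i=\chi_i\ \ (i\geq2),\qquad J=(g_1,\ldots,g_n)B_R.$$
Thus $g_1$ acts on $M$ as $t$, and the other $g_i$ act as zero.

Fix a basis of $B$ over $P$. Let $\Lambda\subset B_R$ be the set of elements whose
coordinates have degree less than $d$ in each variable. Then $B_R$ is the direct sum of the
$R$-modules $\Lambda g^\alpha$ over all $\alpha\in\mathbf{N}^n$. In particular, $B_R$ is a
free module over the polynomial ring $R[g_1,\ldots,g_n]$. It follows that the relations
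among the generators $g_i$ of $J$ are generated by the Koszul relations, and that
$\Sym^2_{B_R}J=J^2$.

Hence there is a $B_R$-linear map $p\colon J\to M$ with
$$p(g_1)=v,\qquad p(g_2)=w,\qquad p(g_i)=0\ \ (i\geq3).$$
(The Koszul relations are respected because $tw=0$.) There is also an $R$-linear map
$\psi\colon J^2\to R$ with $\psi(jj')=b(p(j),p(j'))$. Extend $p$ to an $R$-linear map on
$B_R$ by zero on $\Lambda$. Extend $\psi$ to $B_R$ by zero on $\Lambda$ and on each
$\Lambda g_i$. Since $g_3B_R=\Lambda g_3\oplus g_3J$ and $p(g_3)=0$, we have
\begin{equation}\label{vanish}
\psi(g_3B_R)=0.
\end{equation}
Let $\eta\colon B_R\to R$ be the orientation of $K(g_1,g_2,g_3^2,g_4,\ldots,g_n)$. Then
$$\eta(J^2)=0\qquad\text{and}\qquad\eta(g_3a)=\Res_g(a)\ \text{ for } a\in B_R.$$

Let $F$ be the free $B_R$-module with basis $e,e_1,\ldots,e_{r-1}$. Define a balanced
symmetric form on $F$ by
$$\beta(ae,e)=\psi(a)+\eta(a),\qquad\beta(ae,e_i)=b(p(a),u_i),\qquad
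\beta(ae_i,e_j)=b(au_i,u_j).$$
Let $L=Je\oplus\bigoplus_i B_Re_i$, and define $\theta\colon L\to M$ by $\theta(je)=p(j)$
and $\theta(e_i)=u_i$. Then $\theta$ is surjective, $\beta|_L=\theta^*b$, and $F/L=K(g)$
has rank $\delta d^n$. The elements $g_3ae$ lie in $\ker\theta$, and by \eqref{vanish},
$$\beta(g_3ae,a'e)=\Res_g(aa').$$
Since $\Res_g$ is an orientation of $K(g)$, the hypothesis of Lemma \ref{linear} holds.
So we get a self-dual module $M_t'$ of rank $d+2\delta d^n=(1+\delta m)d$, generated by
$e,e_1,\ldots,e_{r-1}$. The construction commutes with base change.

Define $\rho(M)=M_0'$. Part (2) follows from Lemmas \ref{linear} and \ref{rees}.

For (1), suppose that $w=0$. Then $t$ is arbitrary, and so $M'_t$ is a homotopy from
$\rho\iota(M)$ to $M'_1$. Now set $t=1$. Then $p(j)=jv$ for $j\in J$. Therefore
$a\mapsto av$ is another extension of $p|_J$, and $a\mapsto b(av,v)$ is another extension
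of $\psi|_{J^2}$, which also satisfies \eqref{vanish}. These were the only properties of
the extensions used above, and they are preserved by linear interpolation. So we get a
further homotopy, ending at the form
$$\beta(ae,e)=b(av,v)+\eta(a),\qquad\beta(ae,e_i)=b(av,u_i),\qquad
\beta(ae_i,e_j)=b(au_i,u_j).$$
This form is pulled back from
$$M\sqcup K(\chi_1+1,\chi_2,\chi_3^2,\chi_4,\ldots,\chi_n),$$
and so that is the resulting point of $Q_{(1+\delta m)d,r}$. Deform $\chi_i$ linearly to
$x_i^d$ for $i\geq 2$. This gives $M\sqcup(\chi_1+1)^*E$ with
$E=V(x_1,x_2^d,x_3^{2d},x_4^d,\ldots,x_n^d)$. The scheme $E$ has degree $m$. So the last
map is homotopic to $\sigma_m$, by Lemma \ref{monomial}(1).
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{section:proof}

Let $Q_{d,\infty}$ be the colimit of the $Q_{d,r}$ along $\iota$. Let $\M_\infty$ be the
colimit of $\M_d\to\M_{(1+2\delta)d}\to\cdots$ along the maps
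$\sigma_2,\sigma_4,\ldots$. Thus $H_\infty$ maps to $\M_\infty$.

\begin{lemma}\label{forget}
The map $Q_{d,\infty}\to\M_d$ is an $\A^1$-equivalence, and so is each of its base changes.
\end{lemma}

\begin{proof}
Colimits of presheaves commute with base change. So it suffices to treat the base change
along a point $M\in\M_d(A)$, and we can work with presheaves on $A$-algebras. This base
change is the colimit of the presheaves $\Gen_r$ of generating $r$-tuples of $M$. Let
$\mathbf{m}$ be a tuple of $s$ generators of $M$. The homotopies
$\mathbf{v}\mapsto(\mathbf{v},t\mathbf{m})$ and $\mathbf{v}\mapsto(t\mathbf{v},\mathbf{m})$
show that $\Gen_r\to\Gen_{r+s}$ is homotopic to a constant map. So $\Sing$ of the colimit
is contractible.
\end{proof}

We use the following form of the group completion theorem. Let $x$ be a point of an
$E_\infty$-space, and suppose that the cyclic permutation of $x+x+x$ is homotopic to the
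identity. Then the telescope of addition of $x$ is the localization at $x$
\cite[Proposition 5.1]{BEHKSY}.

\begin{lemma}\label{completion}
The space $\G^X_d(R)$ is the colimit of the spaces $\Sing\M_{d+2\delta j}(R)$ along
addition of $T$. Consequently, $\Sing\M_\infty\simeq\G^X_d$.
\end{lemma}

\begin{proof}
The cyclic permutation of $T^{\oplus3}$ is induced by a product of elementary matrices in
$GL_3(\Z)$, and so it is homotopic to the identity. It remains to see that
$\pi_0\Sing\M(R)$ becomes a group when $T$ is inverted. Given $(M,b)$, choose monic
polynomials $g_i\in R[x_i]$ that kill $M$, and a surjection $K(g)^{\oplus s}\to M$, with
kernel $N$. Apply Lemma \ref{rees}(1) to the diagonal in $(M,b)\oplus(M,-b)$, and then
apply parts (2) and (3). We get
$$(M,b)\oplus(M,-b)\oplus\Hyp(N)\simeq\Hyp(M)\oplus\Hyp(N)\simeq T^{\oplus j}$$
for some $j$, as required. The last statement follows from Lemma \ref{rees}(4).
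\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a $k$-algebra $R$ and a number $i\geq0$. For a presheaf $F$, write $[F]$ for the set of
free homotopy classes of maps $S^i\to\Sing F(R)$. This commutes with sequential colimits.
We show that $[H_\infty]\to[\M_\infty]$ is bijective.

For surjectivity, let $\xi\in[\M_e]$, where $e$ is a degree that occurs in the colimit. By
Lemma \ref{forget}, $\xi$ lifts to some $\zeta\in[Q_{e,r}]$ with $r\geq 2$. Then
$\rho^{r-1}\zeta$ is a class in some $[H_{e'}]$. By Proposition \ref{merge}(2) and Lemma
\ref{compose}, its image in $[\M_{e'}]$ is $\sigma_m\xi$ for some $m$. By \eqref{cofinal},
there is an $m'$ such that $\sigma_{m'}\rho^{r-1}\zeta$ defines a class in $[H_\infty]$
that maps to the class of $\xi$.

For injectivity, suppose that $z,z'\in[H_e]$ have the same image in $[\M_\infty]$. After
increasing $e$, they have the same image in $[\M_e]$. By Lemma \ref{forget},
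$\iota^{r-1}z=\iota^{r-1}z'$ for some $r\geq 2$. Since the maps $\sigma_m$ commute with
$\iota$, Proposition \ref{merge}(1) and Lemma \ref{compose} give
$\rho^{r-1}\iota^{r-1}\simeq\sigma_m$ for some $m$. So $\sigma_mz=\sigma_mz'$. By
\eqref{cofinal}, $z$ and $z'$ agree in $[H_\infty]$.

By Lemma \ref{completion}, $\Sing\M_\infty(R)$ is a union of components of an infinite loop
space. So its fundamental groups act trivially on its homotopy groups. A map into such a
space which is bijective on free homotopy classes of spheres is a weak equivalence. Indeed,
it is bijective on components. It is injective on $\pi_i$, because a freely null-homotopic
sphere is zero in $\pi_i$. It is surjective on $\pi_i$, because based and free homotopy
classes agree in each component of the target.
\end{proof}

\section{Schemes supported at the origin}
\label{section:punctual}

The map $\rho$ adds no new points to the support when $M$ is supported at the origin. That
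is the reason for Theorem \ref{punctual}.

\begin{proof}[Proof of Theorem \ref{punctual}]
Let $X=\A^n$. Define $\M_d^0\subset\M_d$ and $Q^0_{d,r}\subset Q_{d,r}$ by the equations
$\chi_i=x_i^d$. The inclusion $\M^0_d\to\M_d$ is an $\A^1$-equivalence, because scaling the
operators $x_i$ deforms both sides to the presheaf of forms. So
$Q^0_{d,\infty}\to\M_d$ is an $\A^1$-equivalence, by Lemma \ref{forget}. For $M$ in
$Q^0_{d,r+1}$, the module $\rho(M)$ is filtered by $M$ and two copies of
$K(x_1^d,\ldots,x_n^d)$. Thus $\rho$ preserves the presheaves $Q^0$.

Put $\kappa=\rho\iota$. By Proposition \ref{merge}(1), it is homotopic to
$\sigma_{2d^{n-1}}$. It commutes with $\iota$, because if $u_j=0$ in the construction of
$\rho$, then $e_j$ lies in the radical of $\beta$. It follows that
$\rho^{r-1}\iota^{r-1}=\kappa^{r-1}$.

The homotopies of Proposition \ref{merge}(2) define a map from
$\operatorname{colim}_\kappa H_d$ to the colimit of the $\M_e$ along additions of copies of
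$T$. By Lemma \ref{completion}, $\Sing$ of the latter is $\G^X_d$. Now repeat the proof of
Theorem \ref{main}, using $Q_{e,r}$ or $Q^0_{e,r}$. For surjectivity, a class $\xi$ lifts
to $\zeta$, and $\rho^{r-1}\zeta$ maps to $\xi$ plus copies of $T$. Its degree is the
same as that of $\kappa^{r-1}$ applied to $H_e$, so it defines a class in the colimit. For
injectivity, $\iota^{r-1}z=\iota^{r-1}z'$ implies $\kappa^{r-1}z=\kappa^{r-1}z'$. So both
colimits map by $\A^1$-equivalences to $\G^X_d$, compatibly with the inclusion.
\end{proof}

\section{Complex points and real K-homology}

From now on the base field is $\C$, and varieties have the classical topology. Let $X$ be
a smooth connected quasi-projective variety with a base point $x_0$. Let $Q_{d,r}(X)$ be
the scheme of self-dual coherent sheaves of length $d$ on $X$ with $r$ generating sections.
It is of finite type over a Quot scheme, and $Q_{d,1}(X)=H_d(X)$.

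Define $\alpha\colon Q_{d,r}(X)\to Q_{d+1,r+1}(X)$ by adding the skyscraper sheaf at
$x_0$, with the form $\langle1\rangle$, and putting its generator at the start of the
list. Then $\alpha$ commutes with $\iota$. Let $\K(X)$ be the double mapping telescope
along $\alpha$ and $\iota$, starting from $Q_{d,1}(X)$. It comes with a map
$$H_d(X)\to\K(X).$$

\begin{lemma}\label{segal}
Each space $Q_{e,\infty}(X)$ is connected, and $\K(X)$ is weakly equivalent to
$\Omega^\infty_0(ko\wedge X_+)$.
\end{lemma}

\begin{proof}
Let $C_{e,r}(X)$ be Segal's space of finite subsets of $X$ labelled by mutually orthogonal
nonzero subspaces $V_j\subset\R^r$, of total dimension $e$. Labels are added when points
collide. There is a continuous map $C_{e,r}(X)\to Q_{e,r}(X)$: place $V_j\otimes\C$ at the
$j$th point, and take as generators the orthogonal projections of the standard basis of
$\R^r$. It is compatible with $\alpha$, with $\iota$, and with the maps to the symmetric
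power $\Sym^eX$.

We claim that $C_{e,\infty}(X)\to Q_{e,\infty}(X)$ is a weak equivalence. The open sets
$\prod_j\Sym^{e_j}(D_j)$, where the $D_j$ are disjoint coordinate balls, form a basis of
$\Sym^eX$. By \cite[Theorem 6]{McCord}, it suffices to prove the claim over each of them.

Over such a set, $Q_{e,\infty}$ carries orthogonal vector bundles of ranks $e_j$. Consider
the associated principal $\prod O(e_j,\C)$-bundle. A point of its total space consists of
commuting symmetric matrices on each $\C^{e_j}$, with joint spectrum in $D_j$, together
with a generating list. Given a compact family of such points, append a basis to the list,
scale the old generators to zero, and then scale the matrices to the centers of the balls.
This shows that the total space is weakly contractible. The corresponding principal
$\prod O(e_j)$-bundle over $C_{e,\infty}$ is also weakly contractible, since scaling
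retracts it to an infinite Stiefel manifold. As $O(e_j)\to O(e_j,\C)$ is a homotopy
equivalence, the claim follows.

The space $C_{e,\infty}(X)$ is connected. The union $\coprod_eC_{e,\infty}(X)$ is the
value on $X_+$ of the $\Gamma$-space of real vector spaces, and its group completion is
$\Omega^\infty(ko\wedge X_+)$ \cite{Segal74,Segal77}. The cyclic permutation of three
lines lies in the connected group $SO(3)$. So the telescope along $\alpha$ is a component
of the group completion, by the theorem recalled in section \ref{section:proof}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
Let $\real$ be the colimit-preserving functor, from presheaves on affine $\C$-schemes of
finite type to spaces, that takes an affine scheme to its complex points. It inverts
$\A^1$-equivalences. By descent for open covers \cite{DI}, it also takes each
quasi-projective scheme to its complex points. So Theorem \ref{main} and Lemma
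\ref{forget} give weak equivalences
$$H_\infty(X)\simeq\real\M_\infty\qquad\text{and}\qquad Q_{e,\infty}(X)\simeq\real\M_e.$$
By Lemma \ref{rees}(4), the transition maps of $\M_\infty$ are homotopic to additions of
copies of $T$. Since $\real\M_{2\delta}$ is connected, adding $T$ is homotopic to
$\alpha^{2\delta}$. Thus there is a weak equivalence
\begin{equation}\label{compare}
H_\infty(X)\simeq\K(X),
\end{equation}
compatible up to homotopy with the maps from $H_d(X)$. Now apply Lemma \ref{segal}.
\end{proof}

\section{Punctual Gorenstein schemes in dimension three}

To pass from the limit to finite degree, we need to know that large nonreduced schemes occur
only in large codimension. Let $G_e(X)$ denote the Gorenstein locus in $\Hilb_e(X)$. For
a smooth connected threefold $X$, it is smooth and irreducible of dimension $3e$, and the
reduced schemes are dense in it \cite{Kleppe}, \cite[Chapter 4]{Jelisiejew}. The variety
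$H_e(X)$ is an open subset of a vector bundle over $G_e(X)$, meeting every fiber.

The following argument, by interpolation and B\'ezout's theorem, is modeled on the
multiplicity estimates of Tougeron and of Gabrielov and Khovanskii \cite{Tougeron,GK}.

\begin{proposition}\label{codim}
The locus in $G_e(\A^3)$ of schemes supported at the origin has codimension at least
$e^{2/9}$.
\end{proposition}

\begin{proof}
Let $Y$ be an irreducible component of this locus, of codimension $c$. Choose $Z\in Y$ on
no other component, such that its ideal $I$ in the local ring $O$ of the origin has the
smallest number of generators among points of $Y$. By Buchsbaum and Eisenbud \cite{BE},
that number is odd, say $2\ell+1$. Moreover, $I$ is the ideal $\Pf(A)$ of submaximal
Pfaffians of a skew-symmetric matrix $A$ of size $2\ell+1$ with $A(0)=0$. The maximal
ideal $\mathfrak{m}$ satisfies $\mathfrak{m}^{e+1}\subset\mathfrak{m}I$. So we can
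truncate the entries of $A$ to polynomials without changing $I$.

Let $V_j$ be the vector space of skew-symmetric matrices of this size whose entries are
polynomials of degree at most $j$. Choose $N\geq c$ with $A\in V_N$. The generic Pfaffian
ideal is Gorenstein of codimension 3, and the evaluation map on $V_N\times\A^3$ is smooth.
So the universal Pfaffian scheme in $V_N\times\A^3$ is Gorenstein of dimension $\dim V_N$.
In an analytic neighborhood of $(A,0)$ it is finite over $V_N$, and hence flat. This gives
a holomorphic map $f$ from a neighborhood of $A$ in $V_N$ to $G_e(\A^3)$, with $f(A)=Z$.
Since $G_e(\A^3)$ is smooth, $f^{-1}(Y)$ has codimension at most $c$ at $A$.

If $A'(0)\neq0$, then $\Pf(A')O$ can be generated by $2\ell-1$ elements. By the choice of
$Z$, it follows that $A'(0)=0$ for all $A'$ in $f^{-1}(Y)$. Therefore
$$\ell^2\leq\binom{2\ell+1}{2}\leq c.$$

Let $W\subset V_N$ be the set of $A'$ such that $O/\Pf(A')$ has length at least $e$,
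possibly infinite. It is a Zariski closed cone containing $f^{-1}(Y)$. So $W$ has an
irreducible component of codimension at most $c$, and that component contains $0$. Hence
$W\cap V_c$ has an irreducible component $W'$ of codimension at most $c$ in $V_c$.

We claim that $\Pf(A')$ has finitely many zeros in $\A^3$ for some $A'\in W'$. If the zero
set of $\Pf(A')$ is infinite, then for some $i$ it meets the plane $x_i=u$ for all but
finitely many $u$. In particular it meets $c+1$ such planes with $u$ an integer. Fix $i$
and these $c+1$ planes. For any choice of one point on each plane, evaluation at the $c+1$
points is a surjective linear map on $V_c$, by interpolation in $x_i$. So requiring
$\Pf(A')$ to vanish at these points imposes $3(c+1)$ conditions, while the points depend on
$2(c+1)$ parameters. Thus the matrices with infinitely many Pfaffian zeros lie in a
countable union of subvarieties of codimension at least $c+1$. These cannot cover $W'$,
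and the claim is proved.

For such an $A'$, the Pfaffians have degree at most $\ell c$. Three general linear
combinations of them have an isolated common zero at the origin. By B\'ezout's theorem,
$$e\leq\operatorname{length}O/\Pf(A')\leq(\ell c)^3\leq c^{9/2}.\qedhere$$
\end{proof}

\begin{corollary}\label{nonreduced}
Let $X$ be a smooth connected threefold. In $G_e(X)$ or $H_e(X)$, the closed subset of
schemes with no reduced point has codimension at least $e^{2/9}/4$.
\end{corollary}

\begin{proof}
Near a scheme whose connected components have degrees $e_j$, the space $G_e(X)$ is
analytically a product of open subsets of the $G_{e_j}(\A^3)$. For $e_j\geq 2$, the schemes
supported at a single point have codimension at least
$\max(1,e_j^{2/9}-3)\geq e_j^{2/9}/4$ in $G_{e_j}(\A^3)$. Finally,
$\sum e_j^{2/9}\geq e^{2/9}$.
\end{proof}

\section{Proof of Theorem \ref{threefold}}

We first prove stability for affine threefolds. The method is to stratify and reduce to
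configuration spaces, as in \cite{Segal79}. After that, we identify the stable groups using
Theorem \ref{complex}, and we reach all threefolds by descent.

Let $U$ be a smooth connected affine threefold, and let $Y_d$ denote either $H_d(U)$ or
$G_d(U)$. An orientation of a reduced point is a \emph{label} in $\C^*$. Labels are to be
ignored in the case of $G_d(U)$.

A \emph{ray} is a proper map $\gamma\colon[0,\infty)\to U$ with a continuous choice of
labels. By a partition of unity, there is a smooth function $\mu$ on $Y_d$ such that
$\gamma([\mu(Z),\infty))$ misses $Z$. Define the \emph{stabilization} along $\gamma$ by
$$s\colon Y_d\to Y_{d+1},\qquad s(Z)=Z\sqcup\gamma(\mu(Z)).$$
Its homotopy class depends only on the proper homotopy class of $\gamma$. The variety $U$ is
the interior of a compact manifold with boundary. So every ray is properly homotopic to a
straight ray in a collar of the boundary, with constant label.

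\begin{lemma}\label{abelian}
For $d\geq 2$, the group $\pi_1Y_d$ is abelian.
\end{lemma}

\begin{proof}
Since $Y_d$ is a connected complex manifold, $\pi_1Y_d$ is a quotient of the fundamental
group of the reduced locus. That group is the wreath product $\Gamma^d\rtimes S_d$, where
$\Gamma=\pi_1U\times\Z$ if there are labels and $\Gamma=\pi_1U$ if not. In a small
coordinate ball, consider the disc of schemes $V(x_1^2-u,x_2,x_3)$, together with $d-2$
fixed points. Its boundary gives an element $(\gamma_1,\gamma_2,1,\ldots,1;(12))$, with
$\gamma_1$ and $\gamma_2$ central in $\Gamma$, that maps to $1$ in $\pi_1Y_d$.

Conjugation by this element takes the first copy of $\Gamma$ to the second. So these two
commuting copies have the same image, which is therefore abelian. By conjugation, all $d$
copies have this same image, and it is a normal subgroup. It contains the image of $(12)$,
and hence of every transposition. So it is the whole group.
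\end{proof}

We use the following case of a theorem of Krannich \cite[Theorem D]{Krannich}. Consider the
configuration spaces of a connected manifold of dimension at least 2 with nonempty boundary,
with labels in a path-connected space. Take a local system on which the commutator subgroup
of the fundamental group acts trivially. Then the stabilization from $j$ points to $j+1$
points is bijective on homology in degrees at most $(j-2)/3$, and surjective in degrees at
most $j/3$. In particular, its relative homology vanishes in degrees at most $j/3$.

\begin{proposition}\label{stability}
The map $s\colon Y_d\to Y_{d+1}$ is $q$-connected if $q\geq 2$ and $d\geq(3q)^{9/2}$.
\end{proposition}

\begin{proof}
We can assume that $\gamma$ is a straight ray, so that $s$ is smooth. We show that the
relative homology of $s$ vanishes in degrees at most $q$, with coefficients in any local
system $\mathcal{L}$ on $Y_{d+1}$. That suffices. Indeed, $s$ is then bijective on $H_1$,
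and so on $\pi_1$ by Lemma \ref{abelian}. We can then apply the relative Hurewicz theorem to
the universal covers.

For each $e$, filter the subset of $Y_e$ of schemes with no reduced point by closed
subvarieties. Choose the filtration so that each successive difference $\Sigma$ is smooth and
equidimensional, with a constant number of points in the support. Let
$\Sigma_d\subset Y_d$ be the set of disjoint unions of a scheme in $\Sigma$ and $d-e$
reduced points. Near such a union, $Y_d$ is a product of open subsets of $Y_e$ and
$Y_{d-e}$, and $\Sigma_d$ is the inverse image of $\Sigma$ under the first projection. So
$\Sigma_d$ is a complex submanifold, of codimension $c\geq e^{2/9}/4$ by Corollary
\ref{nonreduced}. Order these strata by increasing $e$, and then by the chosen filtration.
They are the successive differences of a filtration of $Y_d$ by open subsets.

We have $s^{-1}(\Sigma_{d+1})=\Sigma_d$. Also, $s$ commutes with the local projections to
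$Y_e$. So $s$ is transverse to $\Sigma_{d+1}$ and identifies the complex normal bundles. By
excision and the Thom isomorphism, it now suffices to show for each $\Sigma$ that
\begin{equation}\label{stratum}
H_{i-2c}(\Sigma_{d+1},\Sigma_d;\mathcal{L})=0\qquad\text{for }i\leq q.
\end{equation}
Here the left side means the relative homology of the map $s$.

If $e=d+1$, then $2c\geq d^{2/9}/2>q$, and so \eqref{stratum} is clear. Suppose that
$e\leq d$. By isotopy extension, $\Sigma_d\to\Sigma$ is a fiber bundle. Its fiber over $Z$
is the configuration space of $d-e$ labelled points in $U-Z$. The map $s$ lies over
$\Sigma$, and on each fiber it is homotopic to the usual stabilization map. By Lemma
\ref{abelian}, Krannich's theorem applies to the restriction of $\mathcal{L}$. The Serre
spectral sequence then gives \eqref{stratum} for $i\leq2c+(d-e)/3$. This includes all
$i\leq q$, because
$$q\leq\frac{d^{2/9}}3\leq\frac{e^{2/9}}3+\frac{d-e}3\leq2c+\frac{d-e}3.\qedhere$$
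\end{proof}

\begin{lemma}\label{rays}
Suppose that $U$ has trivial canonical bundle, and view it as an oriented cover of $\A^3$.
Then each map $\sigma_m$ on $H_d(U)$ is homotopic, in the classical topology, to a composite
of stabilizations along rays.
\end{lemma}

\begin{proof}
Choose a monic polynomial $g\in\C[x_1]$ of degree $dm$ with distinct roots, and
$z\in\C$. For a general choice, none of the lines in $\{g(x_1)=0,\ x_3=z\}$ lies in the
branch locus of $U\to\A^3$. Then $K(g,x_2-\lambda,x_3-z)$ is reduced for all real $\lambda$
beyond some $\lambda_0$. As $\lambda$ varies, it traces out $\delta dm$ disjoint rays.

Let $\lambda(Z)>\lambda_0$ be a continuous function on $H_d(U)$ that exceeds $|x_2|$ on
$Z$. Translate the scheme $K((\chi_1+1)^m,x_2,x_3)$ along $x_2$ until it lies in
$x_2=\lambda(Z)$. It stays disjoint from $Z$, on which $\chi_1+1=1$. Now the coordinate
$x_2$ separates it from $Z$, and so we can deform it linearly to
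$K(g,x_2-\lambda(Z),x_3-z)$. Thus $\sigma_m$ is homotopic to the map that adds one point on
each ray, with the rest of the ray missing $Z$. Sliding these points along their rays gives a
homotopy to the composite of the stabilizations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threefold}]
By Lemma \ref{segal}, it suffices to show that $H_d(X)\to\K(X)$ is $q$-connected.

Let $\mathcal{U}$ be the set of affine open subsets of $X$ that contain $x_0$ and have
trivial canonical bundle. For $U\in\mathcal{U}$, Proposition \ref{stability} and Lemma
\ref{rays} show that $H_d(U)\to H_\infty(U)$ is $q$-connected. By \eqref{compare}, so is
$H_d(U)\to\K(U)$.

The family $\mathcal{U}$ is closed under finite intersections. Every finite subset of $X$
lies in a member of $\mathcal{U}$, because $X$ is quasi-projective and line bundles on a
semilocal scheme are trivial. So the subsets $H_d(U)$ form an open cover of $H_d(X)$, and
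the subsets $\K(U)$ form an open cover of $\K(X)$. In both cases, the intersection of the
subsets for $U$ and $U'$ is the subset for $U\cap U'$. A space is weakly equivalent to the
homotopy colimit of the finite intersections in an open cover \cite{DI}. Since homotopy
colimits preserve $q$-connected maps, $H_d(X)\to\K(X)$ is $q$-connected.
\end{proof}

\section{Dimensions one and two}

Finally, we show that the hypothesis $n\geq 3$ cannot be weakened. The reason is that a
Gorenstein scheme of codimension at most 2 is a local complete intersection, and this
constrains the characteristic classes.

\begin{proposition}\label{low}
For $n\leq 2$ and every $d$, the tautological orthogonal bundle on $H_d(\C^n)$ has
rational Chern classes equal to zero. So the map $H_\infty(\C^n)\to BO$ is not a weak
equivalence, and Theorem \ref{main} fails for $\A^1$ and $\A^2$.
\end{proposition}

\begin{proof}
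Since $H_d(\A^1)$ maps to $H_d(\A^2)$, we can assume that $n=2$. Then $Y=H_d(\A^2)$ is
smooth \cite{Fogarty}. The universal subscheme $i\colon Z\to Y\times\A^2$ is a local
complete intersection of codimension 2, with some normal bundle $N$. The orientation
trivializes $\det N$, and so $c_1(N)=0$.

The subscheme $Z$ is closed in $Y\times\P^2$, and it misses $Y\times\{p\}$ for a point $p$
at infinity. By the projective bundle formula, its class lies in the ideal generated by the
hyperplane class. So $i_*[Z]=0$ in the Chow ring of $Y\times\A^2$. The self-intersection
formula gives $c_2(N)\cap[Z]=0$.

Let $\pi\colon Z\to Y$ be the projection. By the Riemann--Roch theorem for local complete
intersection morphisms \cite[Chapter 18]{Fulton},
$$\operatorname{ch}(\pi_*O_Z)\cap[Y]=\pi_*\bigl(\operatorname{td}(N)^{-1}\cap[Z]\bigr)=d\,[Y].$$
So the rational Chern classes of $\pi_*O_Z$ vanish. On the other hand, $c_2$ of the
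universal bundle is nonzero in $H^4(BO,\Q)$.
\end{proof}

\end{document}
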